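# Codimensions add: prescribing digit frequencies in the continued fraction and in all integer bases at once

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prescribe ergodic digit statistics for the continued fraction of $x$ and for its expansions in any family of pairwise multiplicatively independent bases. We prove that the set of such $x$ has Hausdorff dimension $\max\{0,1-c\}$, where $c$ is the sum of the individual codimensions. The lower bound also holds for the classical one-digit frequency sets and has an analogue for integers. In particular, for every $\varepsilon>0$ there are infinitely many $n$ for which the part of $\binom{2n}{n}$ composed of the primes $3,5,7$ is at most $n^\varepsilon$.

## 1. Introduction

The dimension of a set defined by digit frequencies in one expansion was found by Besicovitch and Eggleston [8] for integer bases, and by Fan, Liao and Ma [10] for continued fractions. Furstenberg's conjectures [12] express the expectation that different expansions of the same number are independent. For frequency sets, independence means that codimensions add under intersection.

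### 1.1 Results

Let $b_1,b_2,\dots\ge2$ be a finite or infinite list of pairwise multiplicatively independent integers, for example all integers that are not perfect powers. *Expansion $0$* is the continued fraction, with Gauss map $S_0$ and convergent denominators $q_n(x)$. *Expansion $i\ge1$* is base $b_i$, with $S_ix=b_ix \bmod 1$. Logarithms are to base $2$ unless indicated.

A *digit law* for expansion $i$ is a shift-invariant probability measure $\mu$ on its digit sequences, also viewed as a measure on $[0,1]$. Put $\chi(\mu)=\log b_i$ for $i\ge1$. For $i=0$ put $\chi(\mu)=2\int|\log x|\,d\mu$, and require this to be finite. Set $\dim\mu=h_\mu/\chi(\mu)$, where $h_\mu$ is the entropy.

Let $G_i(\mu)$ be the set of irrational $x\in(0,1)$ in whose $i$-th expansion every finite word $w$ has frequency $\mu[w]$. For $i=0$ we also require $\frac2n\log q_n(x)\to\chi(\mu)$.

**Theorem 1.** *For each $i\ge0$ let $\mu_i$ be a digit law for expansion $i$, and let $c=\sum_i(1-\dim\mu_i)$. Then $\dim_H\bigcap_iG_i(\mu_i)\ge1-c$. If all the $\mu_i$ are ergodic, then*
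$$\dim_H\bigcap_iG_i(\mu_i)=\max\{0,1-c\}.$$
*The same holds if expansion $0$ is omitted.*

For a probability vector $\vec p$, let $E_i(\vec p)$ be the set of $x$ in whose $i$-th expansion each digit $a$ has frequency $p_a$. For $i\geq1$ its dimension is $-\sum_a p_a\log_{b_i}p_a$ [8]. By [10],
$$\dim_HE_0(\vec p)=\max\{1/2,\ \sup\dim\mu\},$$
where the supremum is over ergodic digit laws with one-digit marginal $\vec p$.

**Theorem 2.** *(a) For all probability vectors $\vec p_0,\vec p_1,\dots$,*
$$\dim_H\bigcap_iE_i(\vec p_i)\ \ge\ 1-\sum_i\bigl(1-\dim_HE_i(\vec p_i)\bigr).$$
*(b) The same holds with expansion $0$ omitted. In that case there is equality whenever $\sum_i\log_{b_i}(b_i\max_ap_{i,a})\le1$.*

For example, the numbers with binary frequencies $(\frac23,\frac13)$ and ternary frequencies $(\frac12,0,\frac12)$ form a set of dimension $(\log3-\frac23)+\log_32-1=0.549\ldots$

**Theorem 3.** *Let $\mu_1,\dots,\mu_k$ be digit laws for the bases $b_1,\dots,b_k$, with $c=\sum_i(1-\dim\mu_i)<1$. For every $\varepsilon>0$ and all large $N$, at least $N^{1-c-\varepsilon}$ integers $0\le n<N$ have the following property. For each $i$, every word $w$ of length at most $1/\varepsilon$ occurs in the $\lceil\log_{b_i}N\rceil$-digit base-$b_i$ expansion of $n$ with frequency within $\varepsilon$ of $\mu_i[w]$.*

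**Corollary 4.** *Let $\mathcal P$ be a finite set of odd primes with $c=\sum_{p\in\mathcal P}\log_p\frac{2p}{p+1}<1$. For every $\varepsilon>0$ and all large $N$, there are at least $N^{1-c-\varepsilon}$ integers $n\le N$ for which the $\mathcal P$-part of $\binom{2n}n$ is at most $n^\varepsilon$. This applies to $\mathcal P=\{3,5,7\}$, where $1-c=0.0259\ldots$*

We also obtain Furstenberg's intersection inequality for continued fractions.

**Theorem 5.** *Let $K_0\subset(0,1)$ be a compact $S_0$-invariant set of irrationals, and let $K_i\subset\mathbb R/\mathbb Z$ be closed and $S_i$-invariant for $1\le i\le k$. Then*
$$\overline{\dim}_B(K_0\cap\dots\cap K_k)\le\max\Bigl\{0,\ \sum_{i=0}^k\overline{\dim}_BK_i-k\Bigr\}.$$

### 1.2 Previous work

The extensions of [10] in [9, 11] treat one expansion at a time. Results on normality in different bases, such as [2, 14, 15, 17], give normality in some expansions and non-normality in others. They do not prescribe non-uniform limiting frequencies in two independent expansions.

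Furstenberg's upper bound for the intersection of two closed invariant sets was proved by Shmerkin [18] and Wu [20]; see also Austin [1]. Corso and Shmerkin [4] extended it to any number of bases. Shmerkin and Usuki [19] treated non-homogeneous self-similar sets under a Diophantine condition. These intersection theorems are upper bounds, and they concern affine maps. To my knowledge, the matching lower bound in Theorems 1 and 2 is new already for bases $2$ and $3$, and the upper bounds involving the Gauss map are also new.

Graham conjectured that $\binom{2n}{n}$ is coprime to $105$ infinitely often. The analogue for two primes is due to Erdős, Graham, Ruzsa and Straus [6]. Bloom and Croot [3], improving [5], proved that infinitely many integers have almost all digits small in several *sufficiently large* bases. For three primes their result applies when the primes exceed $10^{94}$, and it yields $\gg_\varepsilon\log N$ integers up to $N$. Theorem 3 gives their conclusion in the entire range predicted by [3, Conjecture 1], with the predicted exponent.

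We do not prove Graham's conjecture itself, since a small proportion of exceptional digits remains. We also leave open whether equality always holds in Theorem 2 when the right side is positive. The proofs are ineffective.

### 1.3 Method

Following Furstenberg [12], we zoom in on a random point to obtain a stationary process. Theorem 10 says that if this process has positive entropy along the curve on which the expansions describe the same number, then its entropy transverse to that curve is maximal. The proof uses Hochman's inverse theorem [13]. Comparing two nearby projections in this way is an idea of Wu [21], and the near-independence of slope and digits underlies [1, 20].

For the lower bound, concentration of measure shows that all but an exponentially small set of relative positions of the digit grids admit the expected number of continuations. We must show that our construction rarely meets the exceptional set. As in [3, 6], we choose digits block by block. The new point is to use a random rule that sees the current position *only to the precision of one block*. Frequent visits to the exceptional set would then let us compress the digits below the entropy that Theorem 10 requires.

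## 2. The zooming process

### 2.1 Conventions

For a vector $y$, let $[y]_n$ be the dyadic cube of side $2^{-\lfloor n\rfloor}$ containing it. Write $U\preceq V$ if each value of $V$ is compatible with only $O(1)$ values of $U$. Then $H(U\mid V)=O(1)$. Implied constants never depend on scales or times unless we say so. Mutual information is denoted by $I$.

For an event $E$, let $H^E$ be $\Pr(E)$ times the entropy computed under $\Pr(\cdot\mid E)$. Then
$$H^E(U|V)+H^{E^c}(U|V)\le H(U|V)\le H^E(U|V)+H^{E^c}(U|V)+1,\tag{1}$$
with equality on the left if $V$ determines $E$. Writing $\operatorname{Av}$ for an average, the chain rule gives, for bounded $y$,
$$\operatorname{Av}_{0\le t\le n-m}H([y]_{t+m}\mid[y]_t,\mathcal G)=\tfrac mnH([y]_n\mid\mathcal G)+O(m^2/n).\tag{2}$$

For a word $a$ of partial quotients, let $\psi_a$ be the inverse branch, $\Delta(a)=\psi_a[0,1]$ the cylinder, and $q(a)$ the denominator. We use the standard facts that $|\Delta(a)|\asymp q(a)^{-2}$, that $q(a)q(a')\le q(aa')\le2q(a)q(a')$, that reversing $a$ preserves $q(a)$, and that
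$$\log q_n(x)=\sum_{j<n}|\log S_0^jx|+O(1).\tag{3}$$

### 2.2 Frames and trajectories

Fix $k\ge1$, and let $\mathcal I$ be $\{1,\dots,k\}$ or $\{0,\dots,k\}$. The *branches* of base $b$ are the maps $z\mapsto(z+a)/b$ with $0\le a<b$.

We read large partial quotients in small steps, using a *label* $\omega\in\mathbb Z$:

- At label $j\ge0$ the branches are $z/2$, leading to label $j+1$, and $1/(1+z)$, leading to label $-j$.
- At label $j<0$ the branches are $z/2$ and $(z+1)/2$, both leading to label $j+1$.

The images of $[0,1]$ under the available branches always tile $[0,1]$. For an admissible word $w$ of branches, let $\phi_w$ be their composition. If $2^j\le a<2^{j+1}$, then
$$\frac1{a+z}=\frac{2^{-j}}{1+2^{-j}(a-2^j+z)}.$$
So the partial quotients correspond exactly to the first-return words of label $0$, and $a$ takes $2j+1$ branches.

Consider maps $f(z)=\lambda z/(1+\eta z)$ with $\lambda\ne0$ and $0\le\eta\le1$. For a continued fraction branch $\phi$, the map $f\circ\phi-f\circ\phi(0)$ has the same form. The parameter $\eta$ becomes $\eta/2$, $\eta/(2+\eta)$ or $1/(1+\eta)$, and $|\lambda|$ is multiplied by a number in $[1/5,1]$. In particular, the $\phi_w$ have uniformly bounded distortion. Any composition of two branches contracts by a factor of at least $2$.

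A *frame* $F$ consists of such a map $f^i$ for each $i\in\mathcal I$, together with a label if $0\in\mathcal I$. We require
$$1\le|\lambda_i|\le\max(5,b_1,\dots,b_k),\qquad f^i(z)=2^{\theta_i}z\ \text{ for } i\ge1.$$
Let $[F]_R$ consist of the label and the level-$R$ dyadic cube of the real parameters.

A *trajectory* is a sequence $(F_t,z_t,w_t)_{t\ge0}$ of frames, points $z_t\in[0,1]^{\mathcal I}$, and tuples of possibly empty admissible words. The word $w_t^0$ must lead from $\omega_t$ to $\omega_{t+1}$, and coordinatewise
$$z_t=\phi_{w_t}(z_{t+1}),\qquad f_{t+1}=2\bigl(f_t\circ\phi_{w_t}-f_t\circ\phi_{w_t}(0)\bigr).$$
Every $(F_0,z_0)$ starts a trajectory: at each step, read as many branches of the expansion as the condition $|\lambda|\ge1$ permits. The words $w_t$ have bounded length. Trajectories form a Polish space with a continuous shift $\sigma$.

Put $Y_t=f_t(z_t)\in\mathbb R^{\mathcal I}$. We omit the subscript at time $0$. Given $F$, the map $z\mapsto Y$ is uniformly bi-Lipschitz. Write $w_{[0,t)}=w_0\cdots w_{t-1}$. We have:

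- **(T1)** $w_{[0,t)}\preceq(\omega,[z]_t)$ and $[z]_{t+m}\preceq(w_{[0,t)},[z_t]_m)$.
- **(T2)** $F_t$ and $Y-2^{-t}Y_t$ are functions of $(F,w_{[0,t)})$.
- **(T3)** $[F_t]_R\preceq([F]_R,w_{[0,t)})$.

For (T1), the intervals $\phi_{w_{[0,t)}}[0,1]$ have length $\asymp2^{-t}$, and those starting from one label are nested or have disjoint interiors. Property (T2) follows from the definition. For (T3), parameters within $2^{-R}$ give derivatives with ratio $1+O(2^{-R})$ on $[0,1]$. Composing both maps with the same $\phi_w$ preserves this bound. Finally, $\lambda=f'(0)$ and $(1+\eta)^2=f'(0)/f'(1)$.

### 2.3 Entropy rates

Let $A$ be a linear map on $\mathbb R^{\mathcal I}$. For any random trajectory, (T1) and (T2) give
$$H([Y]_{t+m}\mid[Y]_t,[AY]_{t+m},F)\le H([Y_t]_m\mid[AY_t]_m,F_t)+O(1).\tag{4}$$
Put $\Phi_A(n)=H([Y]_n\mid[AY]_n,F)$. Sum (4) along each residue class modulo $m$ and average over the classes. This gives
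$$\Phi_A(n)\le\frac1m\sum_{t<n}\Bigl(H([Y_t]_m\mid[AY_t]_m,F_t)+O(1)\Bigr)+O(m).\tag{5}$$
Hence, for a stationary law $P$, the limit $\gamma_A=\lim\Phi_A(n)/n$ exists, and $m\gamma_A\le\Phi_A(m)+O(1)$. It depends on $A$ only through $\ker A$.

Let $\pi Y=(Y^i-Y^1)_{i\ne1}$. Write $h(P)$ for $\gamma_A$ with $A=0$, and $\gamma(P)$ for $\gamma_\pi$. These are the total entropy and the entropy along the diagonal. Put
$$\alpha_A=h-\gamma_A=\lim\tfrac1nH([AY]_n\mid F).$$

**Lemma 6.** *Let $P$ be stationary, with ergodic decomposition $\int P_\xi\,d\xi$.*

*(a) $\gamma_A(P)=\int\gamma_A(P_\xi)\,d\xi$.*

*(b) $I([z]_n;F)=o(n)$.*

*(c) If $0=n_0\le n_1\le\dots\le n_r$ and $\ker A_1\subset\dots\subset\ker A_r$, then*
$$H([A_1Y]_{n_1},\dots,[A_rY]_{n_r}\mid F)=\sum_j\alpha_{A_j}(n_j-n_{j-1})+o(n_r).$$

*(d) If $P$ is ergodic, then $H^E([Y]_n\mid[AY]_n,F)=\Pr(E)\gamma_An+o(n)$, uniformly over all events $E$ in any extension of the probability space.*

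*Proof.* (a) Conditioning on the invariant σ-algebra gives "$\ge$". Conditioning on a finite invariant partition $\mathcal J$ changes $\Phi_A(n)$ by at most $H(\mathcal J)$. So (5) gives
$$m\gamma_A(P)\le H([Y]_m\mid[AY]_m,F,\mathcal J)+O(1).$$
Let $\mathcal J$ increase to the invariant σ-algebra modulo null sets, and then let $m\to\infty$.

(b) For fixed $R$, the variable $[F]_R$ is countably valued, while $[z]_n$ takes $2^{O(n)}$ values. Truncating $[F]_R$ to finitely many values shows that $I([z]_n;[F]_R)=o(n)$. By (T1), (T3) and stationarity,
$$H([z]_n\mid[F]_R)\le\lceil n/m\rceil\bigl(H([z]_m\mid[F]_R)+O(1)\bigr).$$
Let $n$, then $R$, then $m$ tend to infinity. We get $\limsup H([z]_n)/n\le h=\lim H([z]_n\mid F)/n$.

(c) Let $m\le n$. By the chain rule and (4),
$$H([AY]_n\mid[Y]_m,F)\ge H([Y]_n\mid[Y]_m,F)-\Phi_A(n-m)-O(1)=\alpha_A(n-m)+o(n).$$
Also $H([AY]_n\mid[AY]_m,F)=\alpha_A(n-m)+o(n)$. Now expand the entropy in (c) by the chain rule. In the sense of $\preceq$, the conditioning in the $j$-th term lies between $[A_jY]_{n_{j-1}}$ and $[Y]_{n_{j-1}}$.

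(d) Fix $m$, and let $\iota\geq0$ be the conditional information function of $[Y]_m$ given $([AY]_m,F)$ under $P$. Gibbs' inequality gives
$$H^E([Y_t]_m\mid[AY_t]_m,F_t)\le\mathbb E(1_E\,\iota\circ\sigma^t).$$
Apply (5) under $\Pr(\cdot\mid E)$, and the $L^1$ ergodic theorem to $\iota$. This bounds the entropy in (d) by $\Pr(E)\frac nm(\Phi_A(m)+O(1))+o(n)$, uniformly in $E$. Letting $m\to\infty$ gives the upper bound. The lower bound follows from (1) and the upper bound for $E^c$. ∎

Let $Q_n$ be laws of trajectories, let $T_n\to\infty$, and put $P_n=T_n^{-1}\sum_{t<T_n}\sigma^tQ_n$. If the label is tight under $(P_n)$, then a subsequence of $(P_n)$ converges weakly to a stationary law.

**Lemma 7.** *Suppose that $P_n\to P$.*

*(a) $\gamma(P)\ge\limsup T_n^{-1}H_{Q_n}([Y]_{T_n}\mid\pi Y,F)$.*

*(b) $Rh(P)\le\liminf H_{P_n}([z]_R)+O(1)$ for every $R$.*

*(c) Suppose there are variables $\Xi_t$ such that, uniformly in $n,t,m,y$,*
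$$(F_t,\pi Y_t)\preceq\Xi_t,\qquad Q_n([Y_t]_m=y\mid\Xi_t)\le C2^{-\kappa m}.$$
*Then $\gamma(P_\xi)\ge\kappa$ for almost every $\xi$.*

*Proof.* Put $\Psi_{m,R}=H([Y]_m\mid[\pi Y]_m,[F]_R)$. Along a weakly convergent sequence of laws, $\Psi_{m,R}$ and $H([z]_R)$ converge up to an error $O(1)$ independent of $m,R$. Indeed, in a Skorokhod coupling, with probability tending to one the labels agree and corresponding cubes are equal or adjacent. This proves (b).

By (5) and concavity, the limsup in (a) is at most $(\Psi_{m,R}(P)+O(1))/m$. Let $R\to\infty$ and then $m\to\infty$.

For (c), take an invariant event $E$ with $P(E)>0$, and a continuous $0\le\varphi\le1$ with $\int\varphi\,dP>P(E)/2$. Choose $\tau<T_n$ uniformly, and reweight the joint law of $\tau$ and the trajectory by $\varphi\circ\sigma^\tau$. For large $n$ the normalized density is at most $2/P(E)$, so the relative entropy of the new law is at most $\log(2/P(E))$. Under the new law we therefore have
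$$H([Y_\tau]_m\mid\tau,\Xi_\tau)\ge\kappa m-\log(2C/P(E)).$$
Up to $O(1)$, the same lower bound holds for $\Psi_{m,R}$ under the normalization of $\varphi P_n$. Let $n\to\infty$, then $\varphi\to1_E$ in $L^1(P)$, then $R\to\infty$, then $m\to\infty$. We obtain $\gamma(P(\cdot\mid E))\ge\kappa$. Lemma 6(a) finishes the proof. ∎

## 3. Entropy rigidity

### 3.1 The inverse theorem for almost independent variables

Let $H_r(\mu)$ be the entropy of a probability measure $\mu$ for the dyadic partition of level $r$. A level-$j$ *component* of $\mu$ is its normalized restriction to a $\mu$-random dyadic interval of level $j$, rescaled to $[0,1)$. Given $\varepsilon$ and $m$, call a component *uniform* if $H_m>(1-\varepsilon)m$, and *atomic* if $H_m<\varepsilon m$.

**Hochman's theorem** [13, Theorem 2.7]. *For all $\varepsilon>0$ and $m$ there is $\delta>0$ such that the following holds for all large $r$. If $\mu,\nu$ are probability measures on $[0,1]$ with $H_r(\mu*\nu)<H_r(\mu)+\delta r$, then there are disjoint $J_1,J_2\subset\{1,\dots,r\}$ with $|J_1\cup J_2|>(1-\varepsilon)r$ such that:*

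- *for $j\in J_1$, a level-$j$ component of $\mu$ is uniform with probability $>1-\varepsilon$;*
- *for $j\in J_2$, a level-$j$ component of $\nu$ is atomic with probability $>1-\varepsilon$.*

Let $U_r(\mu)$ be the sum over $1\le j\le r$ of the probability that a level-$j$ component of $\mu$ is uniform. Then for large $r$ and all $\mu,\nu$,
$$H_r(\nu)\le U_r(\mu)+5\varepsilon r+\delta^{-1}\bigl(H_r(\mu*\nu)-H_r(\mu)+1\bigr).\tag{6}$$
Indeed, the last term is always nonnegative, and it is at least $r$ if the hypothesis of Hochman's theorem fails. If the hypothesis holds, then (2) gives $H_r(\nu)\le|J_1|+3\varepsilon r+O(m)$, and $|J_1|\le U_r(\mu)+\varepsilon r$.

**Lemma 8.** *Suppose that for infinitely many $n$ we have random variables $X,V\in[0,1)$ and a σ-algebra $\mathcal G$ with*
$$I([X]_n;[V]_n\mid\mathcal G)=o(n),\qquad H([V]_n\mid\mathcal G)\ge\kappa n,$$
$$H([X+V]_n\mid\mathcal G)\le H([X]_n\mid\mathcal G)+o(n).$$
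*Fix $\varepsilon,m$. Let $E_t$ be the event that the conditional law of $[X]_{t+m}$ given $(\mathcal G,[X]_t)$ has entropy $>(1-\varepsilon)m$. Then, along these $n$,*
$$\liminf\operatorname{Av}_{t\le n-m}\Pr(E_t)\ge\kappa-5\varepsilon.$$

*Proof.* Fix a large $r$. Let $\mu_t$ be the conditional law of $\{2^tX\}$ given $(\mathcal G,[X]_t)$. Let $\nu_t$ be the conditional law of $\{2^tV\}$ given $\mathcal H_t=(\mathcal G,[X]_t,[V]_t)$.

Consider the joint law, given $\mathcal H_t$, of the next $r$ binary digits of $X$ and $V$. Its expected relative entropy with respect to the level-$r$ discretization of $\mu_t\times\nu_t$ is
$$I([X]_{t+r};[V]_{t+r}\mid\mathcal G,[X]_t)\le I([X]_{t+r};[V]_n\mid\mathcal G,[X]_t).$$
The sum of these terms over $t\le n-r$ is at most $rI([X]_n;[V]_n\mid\mathcal G)=o(n)$. By Pinsker's inequality, the two laws are on average $o(1)$-close in total variation. Since $r$ is fixed, continuity of entropy and (2) give
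$$\operatorname{Av}\mathbb EH_r(\mu_t*\nu_t)\le\operatorname{Av}H([X+V]_{t+r}\mid\mathcal H_t)+O(1)\le\tfrac rnH([X+V]_n\mid\mathcal G)+O(1)$$
for large $n$, with absolute implied constants. Also by (2),
$$\operatorname{Av}\mathbb EH_r(\mu_t)=\tfrac rnH([X]_n\mid\mathcal G)+o(1),$$
$$\operatorname{Av}\mathbb EH_r(\nu_t)\ge\tfrac rnH([V]_n\mid\mathcal G,[X]_n)-o(1)\ge\kappa r-o(1).$$
Finally, $\mathbb EU_r(\mu_t)=\sum_{j=1}^r\Pr(E_{t+j})$. Average (6), divide by $r$, and let $n\to\infty$ and then $r\to\infty$. ∎

### 3.2 Gaining one transverse dimension

Suppose frames are written as $F=(\bar F,s)$. Here $s$ lies in a bounded subset of a Euclidean space, $\bar F$ includes the label, and the parameters of $F$ are uniformly Lipschitz in $s$. Call $(F,z)$ and $(F',z')$ *$n$-close* if
$$\bar F=\bar F',\qquad[s]_n=[s']_n,\qquad[z]_{2n}=[z']_{2n}.$$
We write $Y'$ for the vector associated with $(F',z')$.

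**Lemma 9.** *Let $P$ be ergodic. Let $B$ be a linear map and $\ell,\ell_*$ linear functionals. Put $A=(B,\ell)$ and $A_*=(A,\ell_*)$. Assume that $\gamma_A>\gamma_{A_*}$ and that:*

*(i) $\limsup H([s]_n\mid\bar F)/n>0$;*

*(ii) for $n$-close pairs, $[BY']_{2n}\preceq(F,F',[AY]_n,[BY]_{2n})$;*

*(iii) for $n$-close pairs with $|s-s'|\ge2^{-3n/2}$, we have $[\ell_*Y]_{n/4}\preceq(F,F',[AY]_n,[\ell Y'-\ell Y]_{2n})$.*

*Then $\gamma_B-\gamma_A=1$.*

*Proof.* Put $\delta=\gamma_B-\gamma_A=\alpha_A-\alpha_B\le1$ and $\delta_*=\gamma_A-\gamma_{A_*}>0$.

**Step 1: a coupling.** By (i), there are $c_0>0$ and infinitely many $n$ with $H([s]_{3n/2}\mid\bar F,[s]_n)\ge c_0n$. Consider only these $n$. Take a trajectory with law $P$, and let $(F',z')$ be a conditionally independent copy of $(F,z)$ given $\mathcal C=(\bar F,[s]_n,[z]_{2n})$. The two pairs are $n$-close. By Lemma 6(b),
$$I([z]_{2n};F'\mid F)\le I([z]_{2n};F'\mid\bar F,[s]_n)\le I([z']_{2n};F')=o(n).\tag{7}$$
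Let $E=\{|s-s'|\ge2^{-3n/2}\}$. Again by Lemma 6(b),
$$c_0n-o(n)\le H([s]_{3n/2}\mid\mathcal C)=H([s]_{3n/2}\mid\mathcal C,F')\le O(1)+O(n)\Pr(E).$$
So $\Pr(E)$ is bounded below.

**Step 2: a sum without entropy growth.** Put $Z=\ell Y$ and $\mathcal G=(F,F',[AY]_n,[BY]_{2n})$. By (7), conditioning on $F'$ changes each of the following entropies by only $o(n)$. Lemma 6(c) therefore gives
$$H([Z]_{2n}\mid\mathcal G)=\delta n+o(n),\qquad H([Z]_{2n}\mid\mathcal G,[Y]_n)=\delta n+o(n),\tag{8}$$
$$H([Y]_{2n}\mid\mathcal G,[Y]_n)=\gamma_Bn+o(n),\qquad H([\ell_*Y]_{n/4}\mid\mathcal G)=\delta_*n/4+o(n).\tag{9}$$

Let $X=\{2^nZ\}$ and $V=\{2^n(\ell Y'-\ell Y)\}$. The quantity $2^n(\ell Y'-\ell Y)$ is bounded, so taking its fractional part costs only $O(1)$ in entropy. We check the hypotheses of Lemma 8.

The maps in $F$ and $F'$ differ by $O(2^{-n})$ in $C^1$. Hence $[V]_n\preceq(F,F',[Y]_n)$, and (8) gives $I([X]_n;[V]_n\mid\mathcal G)=o(n)$.

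We have $[AY']_n\preceq[AY]_n$. Using (ii), and then Lemma 6(c) for the primed pair,
$$H([X+V]_n\mid\mathcal G)\le H([\ell Y']_{2n}\mid F',[AY']_n,[BY']_{2n})+O(1)=\delta n+o(n).$$
By (8), the right side is $H([X]_n\mid\mathcal G)+o(n)$.

Lemma 6(d), applied to $A$ and to $A_*$, gives
$$H^{E^c}([\ell_*Y]_{n/4}\mid\mathcal G)\le H^{E^c}([\ell_*Y]_{n/4}\mid[AY]_{n/4},F)=\Pr(E^c)\delta_*n/4+o(n).$$
With (9), (1) and (iii), this yields $H([V]_n\mid\mathcal G)\ge\Pr(E)\delta_*n/4-o(n)\ge\kappa n$ for some fixed $\kappa>0$.

**Step 3: conclusion.** Fix $\varepsilon<\kappa/20$ and $m$. Averages are now over $n\le t\le2n-m$. Let $E_t$ be the event that the conditional law of $[Z]_{t+m}$ given $(\mathcal G,[Z]_t)$ has entropy $>(1-\varepsilon)m$. By Lemma 8, $\rho:=\operatorname{Av}\Pr(E_t)\ge\kappa/2$ for large $n$.

Put $\mathcal K_t=(\mathcal G,[Z]_t,[Y]_t)$. Below, $o(m)$ refers to the limit $n\to\infty$ followed by $m\to\infty$. By (2) and (9),
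$$\operatorname{Av}H([Y]_{t+m}\mid\mathcal K_t)=\gamma_Bm+o(m).$$
By (4) and Lemma 6(d),
$$H^{E_t}([Y]_{t+m}\mid\mathcal K_t)\le\Pr(E_t)\gamma_Bm+o(m),$$
$$H^{E_t^c}([Y]_{t+m}\mid\mathcal K_t,[Z]_{t+m})\le\Pr(E_t^c)\gamma_Am+o(m).$$
Subtracting gives $\operatorname{Av}H^{E_t^c}([Z]_{t+m}\mid\mathcal K_t)\ge(1-\rho)\delta m-o(m)$. Therefore, by (2), (8) and the definition of $E_t$,
$$\delta m+o(m)=\operatorname{Av}H([Z]_{t+m}\mid\mathcal G,[Z]_t)\ge\rho(1-\varepsilon)m+(1-\rho)\delta m-o(m).$$
Since $\rho\ge\kappa/2$, this forces $\delta\ge1-\varepsilon$. Let $\varepsilon\to0$. ∎

### 3.3 The rigidity theorem

**Theorem 10.** *If $P$ is ergodic and $\gamma(P)>0$, then $h(P)=|\mathcal I|-1+\gamma(P)$.*

*Proof.* **Case 1: $\mathcal I=\{1,\dots,k\}$.** We may assume $k\ge2$. Let $\mathbf1=(1,\dots,1)$. On the torus $\prod_i\mathbb R/(\log b_i)\mathbb Z$, one time step adds $\mathbf1$ to $\theta$. So the law of $\theta$ on this torus is invariant under the closed group $\Gamma$ generated by $\mathbf1$.

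For $i\ne j$, the ratio $\log b_i/\log b_j$ is irrational. Hence the projection of $\Gamma$ to the coordinates $i,j$ is an infinite closed subgroup. Its Lie algebra is nonzero, and it is not the diagonal, because the diagonal is dense in that $2$-torus. Thus the Lie algebra of $\Gamma$ lies in none of the hyperplanes $\{y_i=y_j\}$. It therefore contains a vector $\beta$ with distinct coordinates.

Write $\theta=\bar F+s\beta$ with $\bar F\perp\beta$. The law of $\theta$ in $\mathbb R^k$ is dominated by the periodic lift of its law on the torus, and this lift is invariant under $\mathbb R\beta$. So the conditional laws of $s$ given $\bar F$ are absolutely continuous. This gives hypothesis (i) of Lemma 9.

Let $W=\operatorname{diag}(\beta)$. The vectors $\mathbf1,W\mathbf1,\dots,W^{k-1}\mathbf1$ form a basis. Let $\ell_1,\dots,\ell_k$ be the dual basis. For $n$-close pairs, $Y'=e^{\tau W}Y+O(2^{-2n})$ with $\tau=(s'-s)\ln2$. Hence there are constants $c_i$ such that
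$$\ell_iY'=\ell_iY+\tau(\ell_{i-1}Y+c_i\ell_kY)+O(2^{-2n})\qquad(2\le i\le k).$$
Put $A_j=(\ell_j,\dots,\ell_k)$ and $A_{k+1}=0$. For $2\le j\le k$, the displayed formula verifies (ii) and (iii) with $B=A_{j+1}$, $\ell=\ell_j$ and $\ell_*=\ell_{j-1}$.

We have $\gamma_{A_2}-\gamma_{A_1}=\gamma(P)>0$. By induction, Lemma 9 gives $\gamma_{A_{j+1}}-\gamma_{A_j}=1$ for $2\le j\le k$. Summing proves this case.

**Case 2: $\mathcal I=\{0,\dots,k\}$.** Forgetting coordinate $0$ gives an ergodic law. This does not decrease $\gamma$, because $\gamma=\lim\frac1nH([Y^1]_n\mid[\pi Y]_n,F)$. Let $BY=(Y^i-Y^1)_{i\ge2}$. Case 1 gives $H([BY]_n\mid\theta)=(k-1)n+o(n)$. By Lemma 6(b), it follows that $\alpha_B=k-1$.

It remains to prove $\gamma_B-\gamma(P)=1$. We apply Lemma 9 with $\ell Y=Y^0-Y^1$ and $\ell_*Y=Y^0$. We take $s=(\lambda,\eta)$ to be the parameters of $f^0$, and $\bar F=(\omega,\theta)$. Then $\gamma_A=\gamma(P)>0=\gamma_{A_*}$. Hypothesis (ii) holds because $BY'-BY=O(2^{-2n})$.

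For (iii), suppose $\ell Y'-\ell Y=y+O(2^{-2n})$. Then $z^0$ lies in the set where the polynomial
$$(\lambda'-\lambda)z+(\lambda'\eta-\lambda\eta')z^2-y(1+\eta z)(1+\eta'z)$$
is $O(2^{-2n})$. Its constant coefficient is $-y$. If $|y|$ is small compared with $|s-s'|$, then one of the other coefficients has size $\gg|s-s'|$. So in all cases some coefficient has size $\gg2^{-3n/2}$. The degree is at most two, so $z^0$ is confined to two intervals of length $O(2^{-n/4})$. This proves (iii).

For (i), note that the label either returns to $0$ infinitely often or tends to $+\infty$. Stationarity excludes the latter. So for some fixed $R$, the event $E$ that the label passes through $0$ during both $[0,R)$ and $[n-R,n)$ has probability at least $1/2$. Constants may now depend on $R$.

On $E$, the word $w^0_{[0,n)}$ consists of a bounded prefix, complete partial quotients $a_1\dots a_N$ with $q(a_1\dots a_N)^2\asymp2^n$, and a bounded suffix. Reading a partial quotient $a$ changes $\eta$ to $1/(a+\eta)$. So just before the suffix, $\eta$ lies in $\Delta(a_N\dots a_1)$, a cylinder of length $\asymp2^{-n}$. The suffix acts on $\eta$ by one of boundedly many bi-Lipschitz maps. Thus $w^0_{[0,n)}\preceq[s_n]_n$ on $E$.

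Also $\bar F_n\preceq F$ on $E$, since the label at time $n$ is bounded and $\theta$ evolves by a rotation. By stationarity and Lemma 6(d),
$$H([s]_n\mid\bar F)\ge H^E([z^0]_n\mid F)-O(1)\ge H^E([Y]_n\mid[\pi Y]_n,F)-O(1)\ge\tfrac12\gamma(P)n-o(n).$$
This proves (i), and the theorem follows. ∎

## 4. Upper bounds

Suppose $Z_n\subset[0,1]^{\mathcal I}$ is a finite set with $O(1)$ points in each dyadic cube of level $T_n$. Suppose also that, for some frame depending on $n$, the vector $\pi Y$ takes $O(1)$ values on $Z_n$. Let $Q_n$ be the law of the trajectory started from this frame and a uniform point of $Z_n$.

If $P_n\to P$, then Lemmas 6(a) and 7(a) and Theorem 10 give
$$\limsup\frac{\log|Z_n|}{T_n}\le\int\max\Bigl\{0,\ \sum_{i\in\mathcal I}e_i(P_\xi)-|\mathcal I|+1\Bigr\}d\xi,\tag{10}$$
where $e_i(P_\xi)=\limsup_m\frac1mH_{P_\xi}([z^i]_m)$. Note that $e_i\le\alpha$ whenever $z^i$ lies almost surely in a fixed countable union of sets of upper box dimension at most $\alpha$.

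**Proof of Theorem 5.** Apply (10) to points $(x,\dots,x)$ with $x\in\bigcap K_i$, starting from label $0$ and the identity maps. Partial quotients are bounded on $K_0$, so the labels are bounded. Under $P$, the point $z^0$ lies in a finite union of Möbius images of $K_0$, and $z^i\in K_i$ modulo $1$. Hence $e_i\le\overline{\dim}_BK_i$. ∎

A *position* is a triple $g=(u,v,\eta)$, where $u\in(\mathbb R/\mathbb Z)^k$, $\eta\in[0,1]$, and $v_1,\dots,v_k$ have a common sign and satisfy $1/b_i<|v_i|\le1$. Its *shape* is $(v,\eta)$. Put
$$g_0(x)=x,\qquad g_i(x)=u_i+\frac{v_ix}{1+\eta x}\bmod1.$$
The associated frame has label $0$, $f^0(z)=\operatorname{sgn}(v_1)z/(1+\eta z)$ and $f^i(z)=z/|v_i|$. For this frame, $\pi Y$ takes $O(1)$ values on the curve $x\mapsto(g_i(x))_i$. The *standard position* is the one with $g_i(x)=x$ for all $i$.

Fix ergodic digit laws $\mu_0,\dots,\mu_k$, and let $c=\sum_i(1-\dim\mu_i)$. Put
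$$N_i(T)=\lfloor T/\chi(\mu_i)\rfloor,\qquad\mathrm{Emp}^i_N(y)=\frac1N\sum_{j<N}\delta_{S_i^jy}.$$
For $i\ge1$, we compare measures by the Kantorovich distance on $\mathbb R/\mathbb Z$, that is, by testing against $1$-Lipschitz functions. For $i=0$, we use the Kantorovich distance on $[0,1]$ plus the absolute difference of the integrals of $\log x$.

Call an irrational $x$ *$(g,T,\varepsilon)$-typical* if $\mathrm{Emp}^i_{N_i(T)}(g_i(x))$ is within $\varepsilon$ of $\mu_i$ for every $i$.

**Proposition 11.** *For every $\zeta>0$ there is $\varepsilon>0$ such that, for all large $T$ and all $g$, the $(g,T,\varepsilon)$-typical points meet at most $2^{(\max\{0,1-c\}+\zeta)T}$ dyadic intervals of level $T$. The same holds with expansion $0$ omitted.*

*Proof.* Otherwise take counterexamples with $\varepsilon_n\to0$ and $T_n\to\infty$. Choose one typical $x$ in each interval that contains one, and let $Z_n$ consist of the corresponding points $(g_i(x))_i$.

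We first check tightness. By (3), the first $N_0(T_n)$ partial quotients are read in time $(1+o(1))T_n$. A partial quotient $a$ takes time $O(1+\log a)$. The empirical measures converge weakly to $\mu_0$ and their integrals of $|\log x|$ converge, so $|\log x|$ is uniformly integrable. Hence the limiting proportion of time spent reading partial quotients larger than $R$ tends to $0$ as $R\to\infty$. The labels are therefore tight, and we may assume $P_n\to P$.

At the remaining times, $z_t^0=\phi_w(S_0^jx)$, where $w$ is the unread part of the current partial quotient. This word lies in a finite set depending on $R$, and each pair $(j,w)$ occurs for $O(1)$ times $t$. So the law of $z^0$ under $P$ is absolutely continuous with respect to $\sum_w\phi_w\mu_0$.

For $i\ge1$ we have $z_t^i=S_i^jz_0^i$ with $j=t/\log b_i+O(1)$. So the law of $z^i$ modulo $1$ is absolutely continuous with respect to $\mu_i$.

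By the Shannon–McMillan–Breiman, Birkhoff and Egorov theorems, $\mu_i$ is carried by countably many sets of upper box dimension at most $\dim\mu_i$. Thus $e_i(P_\xi)\le\dim\mu_i$ for almost every $\xi$, and (10) gives a contradiction. ∎

**Upper bound in Theorem 1.** For each $\varepsilon$, a point of $\bigcap_{i\le k}G_i(\mu_i)$ is typical for the standard position at all large $T$. By Proposition 11, this set is a countable union of sets of upper box dimension at most $\max\{0,1-c\}+\zeta$. For an infinite list of bases, let $k\to\infty$. ∎

**Upper bound in Theorem 2(b).** It suffices to treat finitely many bases. We repeat the preceding argument with $\mathcal I=\{1,\dots,k\}$. Now $Z_n$ consists of diagonal points whose first $\lfloor T_n/\log b_i\rfloor$ digits have frequencies within $\varepsilon_n\to0$ of $\vec p_i$.

Under $P$, the expected number of occurrences of the digit $a$ in $w_0^i$ is $p_{i,a}/\log b_i$. Let $\varphi_i$ be the sum of $-\log p_{i,a}$ over the digits $a$ of $w_0^i$. Then $\int\varphi_i\,dP=\dim_HE_i(\vec p_i)$.

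The word $w^i_{[0,m)}$ has length $m/\log b_i+O(1)$. This, together with Gibbs' inequality, gives
$$\int\varphi_i\,dP_\xi\ge e_i(P_\xi),\qquad\int\varphi_i\,dP_\xi\ge-\log_{b_i}\max_ap_{i,a}.$$
By the hypothesis, $\sum_i\int\varphi_i\,dP_\xi-k+1$ is nonnegative. It therefore bounds the integrand in (10). Integrating over $\xi$ gives the required bound. ∎

## 5. The lower bound at every position

In this section $\mu_0,\dots,\mu_k$ are ergodic, $\mu_0$ uses only partial quotients at most $M$, and $d=1-c>0$. Implied constants may depend on these data.

Let $\mathcal W_L$ be the set of words $a$ over $\{1,\dots,M\}$ such that $q(a)^2\ge2^L$ and no proper prefix of $a$ has this property. Their cylinders have disjoint interiors and length $\asymp2^{-L}$. Let $x_a$ be the number with partial quotients $a,1,1,\dots$, and put
$$\mathcal A(g,L,\varepsilon)=\{a\in\mathcal W_L:\ x_a\text{ is }(g,L,\varepsilon)\text{-typical}\}.$$

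Typicality is stable in the following sense.

**(S)** Let $a\in\mathcal A(g,L,\varepsilon)$, let $x\in\Delta(a)$ be irrational, and let the parameters of $g'$ be within $2^{-L}$ of those of $g$. Then $|a|=N_0(L)+O(\varepsilon L+1)$. Moreover, $\mathrm{Emp}^0_{|a|}(x)$ is within $O(\varepsilon+1/L)$ of $\mu_0$, and $\mathrm{Emp}^i_{N_i(L)}(g_i'(x))$ is within $O(\varepsilon+1/L)$ of $\mu_i$ for $i\geq1$.

The first assertion follows from (3) and the exponential growth of denominators. The others follow because the distances between corresponding orbit points are bounded by a geometric series with sum $O(1)$.

**Lemma 12.** *For every $\varepsilon>0$ there is $\kappa\in(0,1)$ such that, for all large $L$ and every shape,*
$$\operatorname{Leb}\{u:\ |\mathcal A(g,L,\varepsilon)|<2^{(d-\varepsilon)L}\}\le2^{-\kappa L}.$$

*Proof.* Let $\zeta>0$ be small in terms of $\varepsilon$. By Proposition 11 there is $\varepsilon'<\varepsilon/2$ such that $|\mathcal A(g,L,\varepsilon')|\le2^{(d+\zeta)L}$ for all $g$ and all large $L$.

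By the Shannon–McMillan–Breiman and ergodic theorems, at least $2^{(\dim\mu_0-o(1))L}$ words of $\mathcal W_L$ satisfy the $\varepsilon'$-typicality condition for $i=0$. For each such word and each $i\ge1$, the same theorems show that condition $i$ holds for a set of $u_i$ of measure at least $2^{-(1-\dim\mu_i+o(1))L}$. Hence
$$\int|\mathcal A(g,L,\varepsilon')|\,du\ge2^{(d-o(1))L}.$$
So the set $\Omega=\{u:|\mathcal A(g,L,\varepsilon')|\ge2^{(d-\varepsilon)L}\}$ has measure at least $2^{-2\zeta L}$.

Encode $u$ by the first $N_i(L)$ base-$b_i$ digits of each $u_i$. These are at most $kL$ independent digits. Let $\varrho(u)$ be the Hamming distance from the code of $u$ to the set of codes of points of $\Omega$. McDiarmid's inequality [16] bounds each one-sided deviation of $\varrho$ from its mean by $t$ with probability $e^{-2t^2/(kL)}$. Using both tails,
$$\operatorname{Leb}(\Omega)\cdot\operatorname{Leb}\{\varrho\ge r\}\le e^{-r^2/(kL)}.$$

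Changing the $l$-th digit of $u_i$ moves $S_i^j(u_i+y)$ by at most $b_i^{j+1-l}$ for $j<l$, and does not move it for $j\ge l$. So if the codes of $u$ and $u'$ differ in at most $r$ places, the corresponding empirical measures differ by $O((r+1)/L)$.

Take $r=c_1\varepsilon L$ with $c_1>0$ a small constant. If $\varrho(u)<r$, then $\mathcal A(g,L,\varepsilon)$ contains the set $\mathcal A(g',L,\varepsilon')$ belonging to some $u'\in\Omega$. The exceptional set therefore has measure at most $2^{2\zeta L}e^{-c_1^2\varepsilon^2L/k}$. This is exponentially small if $\zeta$ is small enough. ∎

We now remove the exceptional set.

**Theorem 13.** *For every $\varepsilon>0$, all large $T$ and every position $g$,*
$$|\mathcal A(g,T,\varepsilon)|\ge2^{(d-\varepsilon)T}.$$

*Proof.* Let $\varepsilon<d$, take $\kappa$ from Lemma 12, and let $L$ be a large integer. For a word $a$, define the position $g^a$ by
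$$g_i^a(y)=b_i^{m_i}g_i(\psi_a(y))\bmod1\qquad(i\ge1).$$
Here $m_i\ge0$ is chosen so that the derivative at $0$ has modulus in $(1/b_i,1]$. Then $m_i\log b_i=2\log q(a)+O(1)$ and $(g^a)^{a'}=g^{aa'}$.

**Step 1: the random rule.** The *cell* of a position is $([u]_L,[(v,\eta)]_L)$. Put $D=\lceil2^{(d-\varepsilon)L}\rceil\ge2$. Call a cell *good* if it contains a position $g^*$ with $|\mathcal A(g^*,L,\varepsilon)|\ge D$, and *bad* otherwise. By Lemma 12, at most $2^{(k-\kappa)L}$ bad cells lie over each shape cube.

To each good cell, assign a list of $D$ words from one such set $\mathcal A(g^*,L,\varepsilon)$. To each bad cell, assign any $D$ words of $\mathcal W_L$.

Start from $g^{(0)}=g$. At step $j$, choose a block $a^j$ uniformly from the list of the cell of $g^{(j-1)}$, and put $g^{(j)}=(g^{(j-1)})^{a^j}$. Call step $j$ bad if that cell is bad. Let $x$ be the number with partial quotients $a^1a^2\cdots$, and let $t_j=2\log q(a^1\cdots a^j)$. For a constant $C_0$ we have
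$$L\le t_j-t_{j-1}\le L+C_0.$$

Take any sequence of initial positions and any $J_n\to\infty$ such that the expected proportion of bad steps among the first $J_n$ converges, say to $\rho$. We claim that
$$\rho=O\bigl(1/(\kappa L)\bigr).\tag{11}$$
Let $Q_n$ be the law of the trajectory started at $(g_i(x))_i$ in the frame of the $n$-th initial position, and let $T_n=J_nL$. The labels are bounded, so we may assume $P_n\to P$.

**Step 2: the entropy is large.** Let $\Xi_t=(a^1,\dots,a^j)$, where $j$ is the first index with $t_j\ge t$. This determines $x$ to within $O(2^{-t})$. By (T1) and (T2), $(F_t,\pi Y_t)\preceq\Xi_t$.

Given $\Xi_t$, a value of $[Y_t]_m$ confines $x$ to $O(1)$ intervals of length $2^{-t-m}$. This leaves $O(1)$ possibilities for the next $\lfloor m/(L+C_0)\rfloor-1$ blocks. Each block has conditional probability at most $1/2$. So Lemma 7(c) shows that $\gamma(P_\xi)>0$ for almost every $\xi$.

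The first $J_n$ blocks give $D^{J_n}$ equally likely cylinders, each of length at least $2^{-T_n-O(J_n)}$. By Lemma 7(a), $\gamma(P)\ge(\log D-O(1))/L$. Theorem 10 and Lemma 6(a) now give
$$h(P)\ge k+\frac{\log D-O(1)}L.\tag{12}$$

**Step 3: bad steps make the entropy small.** Fix $R$ much larger than $L$. We describe a prefix code for the words $w_{[t,t+R)}$, which determine $[z_t]_R$ up to $O(1)$ choices.

Consider the steps $j$ with $t\le t_{j-1}<t_j\le t+R$. Apart from $O(L)$ symbols at the two ends, the words consist of the blocks $a^j$ and the base-$b_i$ digits passed during these steps. Spend $O(L)$ bits on the two ends and on the shape cube at the first of these steps. Then, for each step in turn, record the following.

1. **The shape cube of $g^{(j-1)}$.** This costs $O(1)$ bits. As in (T3), the first shape cube and the intervening blocks and exponents $m_i$ determine the current shape to within $O(2^{-L})$.
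2. **Whether the step is bad, and whether it is the last.** This costs two bits.
3. **The cube $[u]_L$ of $g^{(j-1)}$.** This costs $kL$ bits at a good step, and $(k-\kappa)L+O(1)$ bits at a bad step.
4. **The block $a^j$.** This costs $\log D+O(1)$ bits, *because the list depends only on the cell*.
5. **The exponents $m_i$ and the base-$b_i$ digits passed.** This costs $O(1)$ bits. Indeed, these are the first $L/\log b_i+O(1)$ digits of a point of $g_i^{(j-1)}(\Delta(a^j))$. The data already recorded locate that point to within $O(2^{-L})$ modulo $1$.

So step $j$ costs at most $kL+\log D+O(1)-\kappa L\,1_{\{j\text{ bad}\}}$ bits. Each step belongs to at most $R$ of the windows with $0\le t<T_n$, and only steps $j\le J_n+R$ occur. Entropy is at most expected code length, so
$$\limsup_nH_{P_n}([z]_R)\le O(L)+R\Bigl(k+\frac{\log D+O(1)}L-\kappa\rho\Bigr).$$
Apply Lemma 7(b) and let $R\to\infty$. Comparing with (12) proves (11).

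**Step 4: counting.** Fix $L$ large. Since $\kappa$ does not depend on $L$, (11) shows that the expected proportion of bad steps among the first $J$ is at most $\varepsilon/2$, for all large $J$ and uniformly in $g$. So at least $D^J/2$ of the possible words $a^1\cdots a^J$ have at most $\varepsilon J$ bad steps.

Given a large $T$, take $J=\lfloor T/(L+C_0)\rfloor-1$. Extend each of these words by $1$'s to a word of $\mathcal W_T$. The resulting words are distinct, and there are at least $2^{(d-2\varepsilon)T}$ of them.

Property (S) applies at every good step. The bad steps, the block boundaries and the added digits account for a proportion $O(\varepsilon+1/L+L/T)$ of each expansion. So all these words lie in $\mathcal A(g,T,C\varepsilon)$, with $C$ independent of $\varepsilon$. Since $\varepsilon$ was arbitrary, the theorem follows. ∎

## 6. Proofs of the lower bounds

**Lemma 14.** *Every digit law $\mu$ is a limit, on cylinders, of ergodic digit laws $\mu^{(r)}$ that use finitely many digits and satisfy $\chi(\mu^{(r)})\to\chi(\mu)$ and $\liminf\dim\mu^{(r)}\ge\dim\mu$.*

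*Proof.* Take the $\mu$-law of the first $r$ digits. For continued fractions, condition on all of them being at most $M_r$, with $M_r$ sufficiently large. Concatenate independent blocks with this law, and average over the $r$ shifts. The resulting laws are ergodic, converge to $\mu$, and have entropy at least $h_\mu-o(1)$.

For continued fractions, the integrals of $\log a_1$ converge by construction. The function $|\log x|-\log a_1(x)$ is bounded and continuous on $\mathbb N^{\mathbb N}$, so $\chi$ converges as well. ∎

**Proposition 15.** *Let $k_r$ be the minimum of $r$ and the number of bases. For each $r$ let $\mu_0^{(r)},\dots,\mu_{k_r}^{(r)}$ be ergodic digit laws using finitely many digits, and suppose that*
$$\liminf_r\Bigl(1-\sum_{i\le k_r}(1-\dim\mu_i^{(r)})\Bigr)\ge d>0.$$
*Then there is a set of Hausdorff dimension at least $d$ all of whose points have the following properties. Each word $w$ occurs in expansion $i$ with frequency $\lim_r\mu_i^{(r)}[w]$, whenever this limit exists. Also $\frac2n\log q_n\to\lim_r\chi(\mu_0^{(r)})$, if this limit exists.*

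*Proof.* After discarding finitely many $r$, the expression in parentheses is positive. The laws then have positive entropy and hence no atoms. Weak closeness to them therefore implies closeness of the frequencies of any finite collection of words.

By Theorem 13 and (S), we can choose arbitrarily large $T_r$ and integers $D_r\ge2^{(d-o(1))T_r}$ with the following property. Every position admits $D_r$ words $a'\in\mathcal W_{T_r}$ such that, throughout $\Delta(a')$:

- in each expansion $i\le k_r$, every word $w$ of length at most $r$ has frequency within $1/r$ of $\mu_i^{(r)}[w]$ in the block of digits passed;
- $2\log q(a')/|a'|$ is within $1/r$ of $\chi(\mu_0^{(r)})$.

We take $T_r$ so large that all bounded errors belonging to stage $r$, including boundary effects, are a proportion $o(1)$ of a block.

Let $g$ be the standard position. Build a tree of words as follows. During stage $r$, extend the current word $a$ by each of the $D_r$ words belonging to $g^a$. Continue stage $r$ for so many generations that two conditions hold in each expansion used so far or at stage $r+1$: the earlier stages are negligible compared with stage $r$, and so is a single block of stage $r+1$. Then every point of the limit set has the stated limits.

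Let $\Sigma_n$ be the sum of the values $T_r$ over the first $n$ generations. Then $\Sigma_{n+1}/\Sigma_n\to1$. The cylinders of generation $n$ have disjoint interiors and length $2^{-(1+o(1))\Sigma_n}$. The uniform measure on the tree gives each of them mass at most $2^{-(d-o(1))\Sigma_n}$. An interval of length $\delta$ therefore has mass at most $\delta^{d-o(1)}$. The mass distribution principle [7] completes the proof. ∎

**Lower bound in Theorem 1.** We may assume $c<1$. Apply Proposition 15 to approximations from Lemma 14, chosen so that $\dim\mu_i^{(r)}\ge\dim\mu_i-r^{-2}$ for $i\le k_r$. If expansion $0$ is omitted, add it with $\mu_0$ the Gauss measure, which has dimension $1$. ∎

**Lower bound in Theorem 2.** For $i\ge1$, let $\mu_i$ be the Bernoulli law with weights $\vec p_i$. If expansion $0$ is omitted, Theorem 1 applies directly. If $\dim_HE_0(\vec p_0)>1/2$, the result follows from Theorem 1 and the formula of [10].

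Suppose that $\dim_HE_0(\vec p_0)=1/2$. Let $\nu_r$ be Bernoulli laws on finitely many digits whose weights tend to $\vec p_0$. Let $\nu_r'$ be the uniform Bernoulli law on $\{M_r,\dots,2M_r-1\}$. It has entropy $\log M_r$, and $\chi(\nu_r')=2\log M_r+O(1)$.

Entropy and $\chi$ are affine. So if $M_r$ grows fast enough, the laws $(1-\frac1r)\nu_r+\frac1r\nu_r'$ have dimensions tending to $1/2$ and one-digit marginals tending to $\vec p_0$. Approximate them by Lemma 14 and apply Proposition 15. ∎

**Proof of Theorem 3.** By Lemma 14 we may assume that the $\mu_i$ are ergodic. They have no atoms, since $c<1$. Approximating the Gauss measure, choose an ergodic $\mu_0$ with bounded partial quotients and dimension as close to $1$ as we wish.

Put $T=\lceil\log N\rceil$ and $m_i=\lceil\log_{b_i}N\rceil$, and take the position $g_i(x)=Nb_i^{-m_i}x$. The first $m_i$ digits of $g_i(x)$ are exactly the base-$b_i$ digits of $\lfloor Nx\rfloor$.

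Apply Theorem 13 with a sufficiently small $\varepsilon'$. For every $a\in\mathcal A(g,T,\varepsilon')$, the integer $\lfloor Nx_a\rfloor$ has the required frequencies. The cylinders $\Delta(a)$ have disjoint interiors and length $\asymp1/N$, so each integer arises from $O(1)$ words. ∎

**Proof of Corollary 4.** For $p\in\mathcal P$, take the uniform Bernoulli law on $\{0,\dots,(p-1)/2\}$. Its codimension is $\log_p\frac{2p}{p+1}$.

By Legendre's formula, the exponent of $p$ in $\binom{2n}n$ is the number of $j\ge1$ with $\{n/p^j\}\ge1/2$. Fix $l$. For such a $j\ge l$, the first $l$ base-$p$ digits of $\{n/p^j\}$ either include a digit larger than $(p-1)/2$ or all equal $(p-1)/2$. These words have total measure at most $2^{-l}$.

Take $l$ large and apply Theorem 3. For any $\varepsilon'>0$ and all large $N$, we obtain at least $N^{1-c-\varepsilon'}$ integers $n<N$ for which the $\mathcal P$-part of $\binom{2n}{n}$ is at most $N^{\varepsilon'}$. Discard those with $n\le N^{(1-c)/2}$, and take $\varepsilon'$ small in terms of $\varepsilon$ and $c$.

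Finally, $\log_32+\log_53+\log_74=2.0259\ldots$, which gives the stated value for $\{3,5,7\}$. ∎

## References

1. T. Austin, *A new dynamical proof of the Shmerkin–Wu theorem*, J. Mod. Dyn. 18 (2022).
2. V. Becher, Y. Bugeaud, T. Slaman, *On simply normal numbers to different bases*, Math. Ann. 364 (2016).
3. T. F. Bloom, E. Croot, *Integers with small digits in multiple bases*, arXiv:2509.02835.
4. E. Corso, P. Shmerkin, *Dynamical self-similarity, $L^q$-dimensions and Furstenberg slicing in $\mathbb R^d$*, arXiv:2409.04608.
5. E. Croot, H. Mousavi, M. Schmidt, *On a conjecture of Graham on the $p$-divisibility of central binomial coefficients*, Mathematika 70 (2024).
6. P. Erdős, R. Graham, I. Ruzsa, E. Straus, *On the prime factors of $\binom{2n}{n}$*, Math. Comp. 29 (1975).
7. K. Falconer, *Fractal Geometry*, Wiley, 1990.
8. H. G. Eggleston, *The fractional dimension of a set defined by decimal properties*, Quart. J. Math. 20 (1949).
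9. A.-H. Fan, T. Jordan, L. Liao, M. Rams, *Multifractal analysis for expanding interval maps with infinitely many branches*, arXiv:1110.2856.
10. A.-H. Fan, L.-M. Liao, J.-H. Ma, *On the frequency of partial quotients of regular continued fractions*, arXiv:0906.3283.
11. A.-H. Fan, M.-T. Li, J.-H. Ma, *Generic points of shift-invariant measures in the countable symbolic space*, arXiv:1601.08019.
12. H. Furstenberg, *Intersections of Cantor sets and transversality of semigroups*, in Problems in Analysis, Princeton, 1970.
13. M. Hochman, *On self-similar sets with overlaps and inverse theorems for entropy*, Ann. of Math. 180 (2014).
14. M. Hochman, P. Shmerkin, *Equidistribution from fractal measures*, Invent. Math. 202 (2015).
15. B. Host, *Nombres normaux, entropie, translations*, Israel J. Math. 91 (1995).
16. C. McDiarmid, *On the method of bounded differences*, in Surveys in Combinatorics, 1989.
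17. W. M. Schmidt, *On normal numbers*, Pacific J. Math. 10 (1960).
18. P. Shmerkin, *On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions*, Ann. of Math. 189 (2019).
19. P. Shmerkin, S. Usuki, *Markov-driven self-similar measures and non-homogeneous slicing*, arXiv:2611.00962.
20. M. Wu, *A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets*, Ann. of Math. 189 (2019).
21. M. Wu, *Projection theorems with countably many exceptions and applications to the exact overlaps conjecture*, arXiv:2503.21923.
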